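\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\grg}{\mathfrak{g}}
\newcommand{\grs}{\mathfrak{s}}
\newcommand{\grm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
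\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\End}{End}

\begin{document}

\begin{center}
{\Large\bf Fredholm $\tau$-functions and the Painlev\'e property\\[4pt]
for the KP and Drinfeld-Sokolov hierarchies}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every germ of a holomorphic solution of the Kadomtsev-Petviashvili (KP) equation has the form $u=2\pa_x^2\log\tau$, where $\tau$ is a Fredholm determinant that is entire in $x$ and of order at most $4$. The bound is attained. It follows that the KP equation has the Painlev\'e property: each local solution continues to a single-valued meromorphic function on the whole $x$-plane. More generally, a local solution of finitely many flows of the KP hierarchy continues meromorphically in all times but the two highest, provided that the orders of these two are coprime. This condition cannot be dropped. The determinant is a Widom constant whose initial data may diverge. For the Drinfeld-Sokolov hierarchy of any simple Lie algebra we obtain a similar representation, which in the orthogonal case is the square of a convergent Pfaffian series. Applications are given to the BKP equation and to the growth of solutions of string equations.
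\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{CGL,CW}, $\tau$-functions of Drinfeld-Sokolov hierarchies and of isomonodromic systems were identified with {\em Widom constants}, which are Fredholm determinants attached to a loop on a circle. Bertola, Del Monte and Harnad \cite{BDH} showed that for orthogonal loops these determinants are squares of Pfaffians. For a hierarchy, such formulae give $\tau$-functions that are entire in the times, as in the theory of Segal and Wilson \cite{SW}. But they require a convergent loop as initial datum, and so describe only special solutions. Divergent initial data are allowed in \cite{Sato,CW}, at the price that $\tau$ becomes a formal series.

It is natural to ask whether an {\em arbitrary} holomorphic solution comes from an entire $\tau$-function. This is a strong form of an old problem. Ablowitz, Ramani and Segur \cite{ARS} conjectured that reductions of integrable equations to ODEs have no movable singularities other than poles. Weiss, Tabor and Carnevale \cite{WTC} and Ward \cite{Ward} formulated the corresponding {\em Painlev\'e property} for the PDEs themselves: solutions should be meromorphic along every noncharacteristic singular hypersurface. The usual Painlev\'e test constructs solutions with poles, and its series converge \cite{KS}, but it does not exclude singularities of other kinds.

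In this work we prove the Painlev\'e property for the KP equation
\begin{equation}\label{KP}
3u_{yy}=\left(4u_t-6uu_x-u_{xxx}\right)_x ,
\end{equation}
in the following global form. {\em Every solution holomorphic near a point $(x_0,y_0,t_0)\in\C^3$ equals $2\pa_x^2\log\tau$, where $\tau$ is a Fredholm determinant, holomorphic for all $x\in\C$ and all $(y,t)$ near $(y_0,t_0)$, with $\log|\tau|\le C(1+|x|^4)$.} No decay, periodicity or reality is assumed. The solutions in question depend on four arbitrary functions of two variables.

For isomonodromic equations the Painlev\'e property is due to Miwa \cite{Miwa} and Malgrange \cite{Mal}. For linear PDEs, continuation across noncharacteristic boundaries is Zerner's theorem \cite{Zer}. The closest earlier work is that of Domrin \cite{Dom1,Dom2}. He treats equations in two variables, such as KdV and the nonlinear Schr\"odinger equation, whose Lax pair consists of matrix polynomials in a spectral parameter. He shows that holomorphic dependence on time forces the scattering data into a Gevrey class, and deduces meromorphic continuation in $x$ and the existence of an entire $\tau$-function. We take this strategy from him. His argument does not apply to \eqref{KP}, which has no such Lax pair, and we know of no earlier proof for it. The new step is a Gevrey estimate for a suitably normalized KP wave function. It is obtained by eliminating the $x$-derivatives from the linear problem and solving the resulting system on the plane $x=x_0$ with $y$, rather than $t$, as the evolution variable.

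Section \ref{sec:spaces} introduces Gevrey families in the Sato Grassmannian and the norms used to estimate them. In Section \ref{sec:widom}, the Widom determinant and its Pfaffian square root are shown to converge for such families (Proposition \ref{prop:widom}).

The main result is Theorem \ref{thm:KP}, proved in Section \ref{sec:KP}. It applies to any finite set of KP flows whose two highest orders are coprime. Corollary \ref{cor:KP} gives its consequences for \eqref{KP}.

Section \ref{sec:DS} treats the Drinfeld-Sokolov hierarchies. Theorem \ref{thm:DS}, which is a Lie algebraic counterpart of Domrin's results, extends the determinant and Pfaffian formulae of \cite{CW,BDH} to all local holomorphic solutions of a flow of degree $m\ge2$ prime to the Coxeter number.

In Section \ref{sec:examples} we show by examples that the main result is sharp, and apply the two theorems to the BKP equation and to the string equations.

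\section{Definition of the spaces and Gevrey norms}
\label{sec:spaces}

Let $V=\C^N$ and
\begin{equation}
\HH:=V((z^{-1}))=\HH_+\oplus\HH_-,\qquad \HH_+:=V[z],\qquad \HH_-:=z^{-1}V[[z^{-1}]],
\end{equation}
with projections $\Pi_\pm$. As in \cite{CGL,BDH}, Fourier modes are labelled by positive half-integers $p,q$. A linear map $\sfd:\HH_+\to\HH_-$ has blocks $\sfd_{qp}\in\End V$, defined by
\[
\sfd(z^{p-\frac12}v)=\sum_q z^{-q-\frac12}\,\sfd_{qp}v .
\]
It determines a point of the big cell of the Sato Grassmannian,
\begin{equation}\label{graph}
W=\{f-\sfd f:\ f\in\HH_+\}.
\end{equation}
The letter $C$ will denote positive constants, which may change from line to line.

\begin{definition}
Let $\gamma>0$. A family of subspaces \eqref{graph}, parametrized by a polydisc $\Omega$, has {\em Gevrey order $1/\gamma$} if the blocks $\sfd_{qp}$ are holomorphic on $\Omega$ and satisfy there
\begin{equation}\label{gevrey}
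\|\sfd_{qp}\|\le \big(C(p+q)\big)^{(p+q)/\gamma}.
\end{equation}
\end{definition}

To verify \eqref{gevrey} we use a variant of the formal norms of Boutet de Monvel and Kr\'ee \cite{BK}. Fix an integer $m\ge2$ and numbers $\delta,r>0$. For a formal series
$F=\sum F_{sab}\,\eps^sy^at^b=\sum_s F_s(y,t)\eps^s$, set
\begin{equation}\label{norm}
|\!|\!|F|\!|\!|:=\sum_{s,a,b\ge0}|F_{sab}|\,\frac{\delta^s\,r^{a+b}\,a!\,b!}{\Gamma(s/m+a+b+1)} .
\end{equation}
For vectors and matrices we add the norms of the entries. Let $I$ denote integration with respect to $y$, starting from $y=0$.

\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item[(a)] The norm \eqref{norm} is submultiplicative, and $|\!|\!|F|\!|\!|\le2\sum|F_{sab}|\delta^sr^{a+b}$.
\item[(b)] The operators $\eps^m\pa_y$ and $\eps^m\pa_t$ have norm at most $\delta^m/r$. The operator $I$ has norm at most $r$, and $I\pa_y$, $I\pa_t$ have norm at most $1$.
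\item[(c)] If $|\!|\!|F|\!|\!|<\infty$, each $F_s$ is holomorphic for $|y|,|t|<r/4$, and there
\[
|F_s|\le 2\,|\!|\!|F|\!|\!|\,(2/\delta)^s\,\Gamma(s/m+1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sigma=s/m$ and $k=a+b$. The function $\Gamma(X+X'+1)/\big(\Gamma(X+1)\Gamma(X'+1)\big)$ is nondecreasing in $X,X'\ge0$, since $\Gamma'/\Gamma$ is increasing. Hence
\[
\binom{a+a'}{a}\binom{b+b'}{b}\le\binom{k+k'}{k}\le
\frac{\Gamma(\sigma+\sigma'+k+k'+1)}{\Gamma(\sigma+k+1)\Gamma(\sigma'+k'+1)},
\]
which is submultiplicativity for monomials. The second claim of (a) follows from $a!\,b!\le k!\le2\Gamma(\sigma+k+1)$. Part (b) is checked directly on monomials. For (c), we have
\[
|F_s|\le|\!|\!|F|\!|\!|\,\delta^{-s}\sum_{k\ge0}\frac{\Gamma(\sigma+k+1)}{2^k\,k!}
=|\!|\!|F|\!|\!|\,\delta^{-s}\,2^{\sigma+1}\Gamma(\sigma+1).\qedhere
\]
\end{proof}

In particular, let $c(y,t,\eps)$ be a convergent series, and fix $r$ small. Then multiplication by $c$ and the operators
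\begin{equation}\label{parts}
Ic\,\pa_y=I\pa_y\circ c-Ic_y,\qquad Ic\,\pa_t=I\pa_t\circ c-Ic_t
\end{equation}
are bounded uniformly as $\delta\to0$, while multiplication by $\eps$ has norm $O(\delta)$.

\section{The Widom $\tau$-function for divergent initial data}
\label{sec:widom}

Let $J$ be a finite list of positive integers less than $m$, containing $1$. We write $\xb=(x_j)_{j\in J}$ for the corresponding times, and $x:=x_1$. Let $\Lambda_j(z)\in\End V[z]$ be commuting matrix polynomials, with $\Lambda_1(z)=\Lambda_1(0)+zE$, and set
\begin{equation}
g(\xb,z):=\exp\sum_{j\in J}x_j\Lambda_j(z),\qquad R(\xb):=1+\sum_{j\in J}|x_j|^{m/(m-j)} .
\end{equation}
We assume that for every $\eta>0$ there is a constant $C_\eta$ such that
\begin{equation}\label{gbound}
\|g(\xb,z)^{\pm1}\|\le\exp\big(\eta|z|^\gamma+C_\eta R(\xb)\big)\qquad\text{for all }\xb,z .
\end{equation}
By Young's inequality, this holds for $N=1$, $\Lambda_j=z^j$ and $\gamma=m$.

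Write $g=\sum g_kz^k$ and $g^{-1}=\sum g^-_kz^k$. The operator $\sfa:=g\,\Pi_+g^{-1}$, restricted to $\HH_-$, has blocks
\begin{equation}\label{ablocks}
\sfa_{pq}=\sum_{k=q+1/2}^{p+q}g_{p+q-k}\,g^-_k .
\end{equation}
It vanishes at $\xb=0$, and each of its Taylor coefficients in $\xb$ has finitely many nonzero blocks.

\begin{definition}
The {\em Widom $\tau$-function} of $W$ is
\begin{equation}\label{tau}
\tau:=\det\left(\II-\sfa\sfd\right).
\end{equation}
\end{definition}

If $W=\Psi_-\HH_+$ for a loop $\Psi_-$ analytic outside a circle, this is the Widom constant of $\Psi_-^{-1}g$ used in \cite{CGL,BDH}.

\begin{proposition}\label{prop:widom}
Let $W$ be a family of Gevrey order $1/\gamma$ on $\Omega$, and assume \eqref{gbound}.
\begin{enumerate}
\item[(a)] After a diagonal conjugation, $\sfa\sfd$ is of trace class. The determinant \eqref{tau} is holomorphic on $\C^J\times\Omega$, equals $1$ at $\xb=0$, and satisfies
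\begin{equation}\label{growth}
|\tau|\le\exp\Big(C+C\sum_{j\in J}|x_j|^{2m/(m-j)}\Big).
\end{equation}
\item[(b)] There are holomorphic maps $\tau_s:\C^J\times\Omega\to\End V$, $s\ge1$, each satisfying a bound \eqref{growth}, with the following property. Fix a point of $\Omega$, and let $G=\II+\sum_{s\ge1}G_sz^{-s}$, where the $G_s$ are formal power series in $\xb$. Suppose that the columns of all Taylor coefficients of $gG$ lie in $W$. Then
\begin{equation}\label{Gs}
G_s=\tau_s/\tau,\qquad \pa_x\log\tau=-\tr(EG_1).
\end{equation}
\item[(c)] Suppose that the $\Lambda_j$ are skew symmetric, and that $W$ is isotropic for the form $(f,f'):=\operatorname{res}_z f^{\,t}f'$. Then the matrices $\sfa,\sfd$ are skew symmetric, and
\begin{equation}\label{pf}
\tau=\tau_O^2,\qquad \tau_O:=\sum_S\Pf(\sfa_S)\Pf(\sfd_S).
\end{equation}
Here $S$ runs over the finite sets of row indices of even cardinality, or equivalently over the corresponding $N$-tuples of strict partitions. The series converges absolutely and locally uniformly on $\C^J\times\Omega$.
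\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $\omega_p:=(\kappa p)^{p/\gamma}$ and $\nu:=p+q$. By convexity,
$(\kappa\nu/2)^{\nu/\gamma}\le\omega_p\omega_q\le(\kappa\nu)^{\nu/\gamma}$. Define
\[
\tilde\sfd_{qp}:=\frac{\sfd_{qp}}{\omega_p\omega_q},\qquad \tilde\sfa_{pq}:=\omega_p\omega_q\,\sfa_{pq},
\]
so that $\tilde\sfa\tilde\sfd$ is diagonally conjugate to $\sfa\sfd$. By \eqref{gevrey} we can fix $\kappa$ so large that $\|\tilde\sfd_{qp}\|\le e^{-\nu}$. Cauchy's inequalities on the circle $|z|=\rho$ give
\begin{equation}\label{cauchy}
\|g_k\|,\ \|g_k^-\|\le\rho^{-k}\exp(\eta\rho^\gamma+C_\eta R).
\end{equation}
Fix $\eta$ with $2\eta\kappa e^{3\gamma}\le1$, and take $\rho=e^3(\kappa\nu)^{1/\gamma}$. The sum \eqref{ablocks} has at most $\nu$ terms, so
\[
\|\tilde\sfa_{pq}\|\le\nu\,e^{-3\nu}e^{\nu+2C_\eta R}\le e^{2C_\eta R-\nu}.
\]
Thus each row of $X:=\tilde\sfa\tilde\sfd$ with block index $p$ has $\ell^1$ norm at most $e^{CR-p}$, and $X$ is of trace class. A principal minor is bounded by the product of the $\ell^1$ norms of its rows. Hence the expansion of $\det(\II-X)$ in principal minors converges locally uniformly, and
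\begin{equation}\label{detbound}
|\det(\II-X)|\le\prod_p\big(1+e^{CR-p}\big)^N\le e^{CR^2}.
\end{equation}
This gives \eqref{growth}.

(b) Let $\Phi:=gG$ and $\Phi_+:=\Pi_+\Phi$. By hypothesis $\Phi=\Phi_+-\sfd\Phi_+$. Apply $g\Pi_+g^{-1}$ to this equality. Since $\Pi_+G=\II$, we obtain
\[
(\II-\sfa\sfd)\Phi_+=g .
\]
Let $\ell_s(f)$ be the coefficient of $z^{-s}$ in $g^{-1}f$. It vanishes on $\HH_+$, and its blocks on $\HH_-$ are $g^-_{q+1/2-s}$. Therefore
\begin{equation}\label{Gformula}
G_s=-\ell_s\,\sfd\,(\II-\sfa\sfd)^{-1}g .
\end{equation}
This is an identity of formal series in $\xb$, each coefficient of which is a finite sum.

Put $\tilde g_p:=\omega_pg_{p-1/2}$ and $(\tilde\ell_s)_q:=\omega_qg^-_{q+1/2-s}$. Using \eqref{cauchy} with $\rho=e^3(\kappa p)^{1/\gamma}$, we see that $\|\tilde g_p\|$ and $\|(\tilde\ell_s)_p\|$ are at most $e^{CR-p}$, with $C$ depending on $s$. Let $\tilde g^{(k)}$ be the $k$th column of $\tilde g$ and $\tilde\ell_s^{(i)}$ the $i$th row of $\tilde\ell_s$, and define
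\[
(\tau_s)_{ik}:=\det\big(\II-\tilde\sfa\tilde\sfd-\tilde g^{(k)}\tilde\ell_s^{(i)}\tilde\sfd\big)-\tau .
\]
The estimate \eqref{detbound} applies to this determinant as well. By the formula for the determinant of a rank one perturbation, $\tau_s/\tau$ has the Taylor series \eqref{Gformula}.

Finally, $[\Lambda_1,\Pi_+]f$ equals $-E$ times the coefficient of $z^{-1}$ in $f$. So $\pa_x\sfa=g[\Lambda_1,\Pi_+]g^{-1}=-gE\ell_1$, and
\[
\pa_x\log\tau=\tr\big(E\,\ell_1\sfd(\II-\sfa\sfd)^{-1}g\big)=-\tr(EG_1).
\]

(c) The spaces $\HH_\pm$ are isotropic, and their monomial bases are dual to each other. Isotropy of $W$ says that $\sfd$ is skew symmetric. The adjoint of $g\Pi_+g^{-1}$ is $\II-g\Pi_+g^{-1}$, so $\sfa$ is skew symmetric too. For finite skew symmetric matrices, \eqref{pf} is a known identity \cite{JLW,BDH}. Its terms do not change when $\sfa,\sfd$ are replaced by $\tilde\sfa,\tilde\sfd$, and
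\[
\sum_S|\Pf(\tilde\sfa_S)\Pf(\tilde\sfd_S)|\le\Big(\sum_S|\det\tilde\sfa_S|\Big)^{1/2}\Big(\sum_S|\det\tilde\sfd_S|\Big)^{1/2}.
\]
Both sums on the right converge locally uniformly, as in \eqref{detbound}. We may therefore pass to the limit of finite sections.
\end{proof}

\section{Fredholm $\tau$-functions for the KP hierarchy}
\label{sec:KP}

\subsection{Zakharov-Shabat systems and formal wave functions}

Fix integers $2\le m<n$ and a set $J\subset\{1,\dots,m-1\}$ containing $1$. Besides $\xb$ we use two more times, $y:=x_m$ and $t:=x_n$. Write $\pa:=\pa_x$, and let $O(\pa^k)$ denote a formal pseudodifferential operator of order at most $k$. Consider
\begin{equation}
\LL=\pa+\sum_{i=1}^{n-1}a_i\pa^{-i},\qquad B_j:=(\LL^j)_+,\qquad D_j:=\pa_{x_j}-B_j,
\end{equation}
where $(\cdot)_+$ is the differential part. The {\em Zakharov-Shabat system} \cite{ZS} for these times is
\begin{equation}\label{ZS}
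[D_i,D_j]=0,\qquad i,j\in J\cup\{m,n\}.
\end{equation}

For $(m,n)=(2,3)$ we have $B_2=\pa^2+u$ and $B_3=\pa^3+\frac32u\pa+v$, where $u=2a_1$ and $v=3(a_2+\pa a_1)$. The system reads
\[
v_x=\tfrac34(u_y+u_{xx}),\qquad v_y=u_t+\tfrac34u_{xy}-\tfrac14u_{xxx}-\tfrac32uu_x .
\]
Its compatibility condition is \eqref{KP}. So every local holomorphic solution of \eqref{KP} gives one of \eqref{ZS}.

Since $B_m=\LL^m+O(\pa^{-1})$, we have $B_m^{j/m}=\LL^j+O(\pa^{j-m-1})$. Hence
\begin{equation}\label{roots}
B_n=B_m^{n/m}+O(\pa^{n-m-1}),\qquad B_j=(B_m^{j/m})_+\quad(j<m).
\end{equation}

Let a solution of \eqref{ZS} be holomorphic on a polydisc centred at the origin. Until Section \ref{sec:main} we set $x_j=0$ for $j\in J\setminus\{1\}$, and put $\phi:=zx+z^my+z^nt$.

\begin{lemma}\label{lem:wave}
There is a series $w=1+\sum_{s\ge1}w_s(x,y,t)z^{-s}$, with coefficients holomorphic on the polydisc, such that $\psi:=e^\phi w$ satisfies
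\begin{equation}\label{wave}
D_m\psi=D_n\psi=0,\qquad w|_{x=y=0}=1 .
\end{equation}
\end{lemma}

\begin{proof}
The equation $D_m(e^\phi w)=0$ expresses $mz^{m-1}\pa_xw$ as a differential operator of degree at most $m-2$ in $z$, applied to $w$. So for each Laurent series $f$ in $z^{-1}$, with coefficients holomorphic in $(y,t)$, it has a unique Laurent series solution with $w|_{x=0}=f$. Define
\[
\mathcal E(f):=e^{-\phi}D_n(e^\phi w)\big|_{x=0}.
\]
Since $D_n(e^\phi w)$ is also annihilated by $D_m$, it vanishes if $\mathcal E(f)=0$. The map $\mathcal E$ is linear over $\C((z^{-1}))$ and can be applied term by term. We claim that for $f$ independent of $z$,
\begin{equation}\label{Elead}
\mathcal E(f)=-\frac nm\,z^{n-m}f_y+O(z^{n-m-1}).
\end{equation}

The claim is local and linear, so we may assume that $f$ has no zeros. Write $e^\phi w=Ke^\phi$, where $K=f+O(\pa^{-1})$. Then $B_mK=K\pa^m+K_y$, so
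\[
K^{-1}B_mK=\pa^m+f_y/f+O(\pa^{-1}).
\]
Raising this to the power $n/m$ and using \eqref{roots} gives
\[
K^{-1}B_nK=\pa^n+\frac nm\frac{f_y}{f}\,\pa^{n-m}+O(\pa^{n-m-1}).
\]
Now $D_n(Ke^\phi)=(K_t+K\pa^n-B_nK)e^\phi$, and $K_t$ has order at most $0\le n-m-1$. This proves \eqref{Elead}.

Take $f=1+\sum_{s\ge1}f_sz^{-s}$. By \eqref{Elead}, the equation $\mathcal E(f)=0$ determines $\pa_yf_s$ in terms of the preceding coefficients. Solve it recursively with $f_s(0,t)=0$.
\end{proof}

\begin{remark}
The functions $f_s(0,t)$ could have been prescribed arbitrarily. Thus a general formal wave function satisfies no growth estimate, and a normalization such as \eqref{wave} is essential in what follows.
\end{remark}

\subsection{Gevrey estimates}

Give $\pa$ weight $1$, $\pa_y$ weight $m$, and functions weight $0$. Repeated use of $\pa^m\psi=\pa_y\psi-(B_m-\pa^m)\psi$ shows, by induction on the weight, that for $k=mq+j$ with $0\le j<m$,
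\begin{equation}\label{reduce}
\pa^k\psi=\pa_y^q\pa^j\psi+\sum_{\substack{0\le j'<m\\ mq'+j'<k}}c_{q'j'}(x,y,t)\,\pa_y^{q'}\pa^{j'}\psi ,
\end{equation}
with holomorphic coefficients. Set
\[
\eps:=z^{-1},\qquad Y:=\eps^m\pa_y,\qquad T:=\eps^n\pa_t,\qquad
v_j:=(1+\eps\pa)^jw\big|_{x=0}\quad(0\le j<m).
\]
Then $v_j=1+O(\eps)$, and
\begin{equation}\label{basis}
e^{-\phi}\,\pa_y^q\pa^j\psi\big|_{x=0}=z^{mq+j}(1+Y)^qv_j .
\end{equation}

\begin{proposition}\label{prop:gevrey}
If $m$ and $n$ are coprime, there are $r,\delta>0$ with $\delta^m\le r$ such that $|\!|\!|v_j|\!|\!|<\infty$ for all $j$.
\end{proposition}

\begin{proof}
We first derive a closed system on the plane $x=0$. For $0\le j<m$ write
\[
n+j=mq_j+\pi(j),\qquad 0\le\pi(j)<m .
\]
By coprimality, the permutation $\pi$ is a single cycle. Summing over $j$ gives $\sum q_j=n$. Apply \eqref{reduce} to the right side of $\pa_t\pa^j\psi=\pa^jB_n\psi$, put $x=0$, and multiply by $\eps^{n+j}e^{-\phi}$. By \eqref{basis} the result is
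\begin{equation}\label{plane}
(1+T)v_j=(1+Y)^{q_j}v_{\pi(j)}+\eps\sum_{q,l}c_{jql}\,(1+Y)^qv_l .
\end{equation}
The sum is finite, and the $c_{jql}$ are polynomials in $\eps$ with coefficients holomorphic in $(y,t)$.

Let $\bar v_j$ be the part of $v_j$ of degree at most $m$ in $\eps$. Write $v_j=\bar v_j\xi_j$, so that the column vector $\xi=(\xi_0,\dots,\xi_{m-1})^t$ satisfies
\[
\xi=\one+O(\eps^{m+1}),\qquad \one:=(1,\dots,1)^t .
\]
Substitute this in \eqref{plane}, move all coefficients to the left of $Y$ and $T$, and divide the $j$th equation by $\bar v_j$. We get
\begin{equation}\label{system}
P_0\xi+\sum_{i\ge1}P_iY^i\xi=T\xi ,
\end{equation}
with finitely many matrices $P_i$, holomorphic in $(y,t,\eps)$ near the origin. If $P_\pi$ is the permutation matrix defined by $(P_\pi\xi)_j=\xi_{\pi(j)}$, then
\[
P_0|_{\eps=0}=P_\pi-\II,\qquad P_1|_{\eps=0}=\operatorname{diag}(q_j)\,P_\pi .
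\]
Since $Y\one=T\one=0$, equation \eqref{system} also shows that $P_0\one$ is divisible by $\eps^{m+1}$.

Next we turn \eqref{system} into a fixed point equation. Write $\xi=f\one+\zeta$ with $\zeta_0=0$. By the normalization \eqref{wave}, $f=\xi_0$ equals $1$ at $y=0$. Let $Q$ be the matrix obtained from $P_0$ by replacing column $0$ with $P_1\one$. Then \eqref{system} becomes
\begin{equation}\label{Qsystem}
Q\,(Yf,\zeta_1,\dots,\zeta_{m-1})^t=-fP_0\one-P_1Y\zeta-\sum_{i\ge2}P_iY^i\xi+T\xi .
\end{equation}
The matrix $Q$ is invertible at $\eps=0$. Indeed, since $\pi$ is a cycle, columns $1,\dots,m-1$ of $P_\pi-\II$ form a basis of the space of vectors whose entries sum to zero. The entries of $P_1\one$ sum to $n\neq0$.

Multiply \eqref{Qsystem} by $Q^{-1}$, and let $c$ denote various matrices holomorphic near the origin. The last $m-1$ rows give
\[
\zeta=\eps^{m+1}cf+cY\zeta+\sum_{i\ge2}cY^i\xi+cT\xi=:\KK_1\xi ,
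\]
where $f$ and $\zeta$ are regarded as linear functions of $\xi$. The first row is divisible by $\eps^m$. Divide it by $\eps^m$, integrate in $y$, and substitute $\zeta=\KK_1\xi$. This gives
\[
f=1+I(\eps cf)+Ic\,\pa_y(\KK_1\xi)+\sum_{i\ge2}Ic\,\pa_y(Y^{i-1}\xi)+Ic\,\pa_t(\eps^{n-m}\xi)=:1+\KK_0\xi .
\]
Thus $\xi=\one+\KK\xi$, where $\KK\xi:=(\KK_0\xi)\one+\KK_1\xi$.

Fix $r$ small. Every term of $\KK$ contains a factor $\eps$, $Y$ or $T=\eps^{n-m}\cdot\eps^m\pa_t$. By Lemma \ref{lem:norm} these factors have norm $O(\delta)$. The remaining factors are $c$, $I$ and the operators \eqref{parts}, which are uniformly bounded. So $\KK$ has norm less than $1$ when $\delta$ is small. It also raises the order in $\eps$. The formal solution of $\xi=\one+\KK\xi$ is therefore unique and equals $\sum_k\KK^k\one$, which has finite norm. The same then holds for $v_j=\bar v_j\xi_j$.
\end{proof}

For each $(y,t)$, let $W(y,t)\subset\C((z^{-1}))$ be the linear span of the series
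\[
e^{-\phi}\pa^k\psi\big|_{x=0}=z^k+O(z^{k-1}),\qquad k\ge0 .
\]
This is a subspace of the form \eqref{graph}, with $N=1$.

\begin{proposition}\label{prop:W}
If $m$ and $n$ are coprime, the family $W(y,t)$ has Gevrey order $1/m$ on some polydisc $\Omega$ centred at the origin.
\end{proposition}

\begin{proof}
Let $\Omega=\{|y|,|t|<r/4\}$. By \eqref{reduce}, the series \eqref{basis} form another basis of $W$. For $k=mq+j$, write this basis element as
\[
z^k(1+Y)^qv_j=z^k+\sum_{d\ge1}b_{k,d}\,z^{k-d}.
\]
Put $\sigma=d/m$. Only the terms $\binom qi Y^iv_j$ with $i\le\sigma$ contribute to $b_{k,d}$, and $|\!|\!|Y^iv_j|\!|\!|\le|\!|\!|v_j|\!|\!|$. Lemma \ref{lem:norm}(c) gives
\[
|b_{k,d}|\le C^d\,\Gamma(\sigma+1)\sum_{i\le\sigma}\frac{q^i}{i!}\qquad\text{on }\Omega .
\]
With $\theta=\sigma/(q+\sigma)$, the sum is at most $\theta^{-\sigma}e^{\theta q}\le\big(e(q+\sigma)/\sigma\big)^\sigma$. Also $\Gamma(\sigma+1)\le(\sigma+1)^\sigma\le e\sigma^\sigma$. Hence
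\begin{equation}\label{bkd}
|b_{k,d}|\le C^d(k+d)^{d/m}.
\end{equation}

Now let $p,q$ be positive half-integers and $\nu=p+q$. The element of $W$ with polynomial part $z^{p-1/2}$ is found by back substitution. This expresses $\sfd_{qp}$ as a signed sum of products
\[
b_{k_0,\,k_0-k_1}\,b_{k_1,\,k_1-k_2}\cdots b_{k_l,\,k_l+q+1/2},\qquad p-\tfrac12=k_0>k_1>\dots>k_l\ge0 .
\]
There are at most $2^\nu$ products. In each one the second indices add up to $\nu$, and every factor $b_{k,d}$ has $k+d\le2\nu$. So \eqref{bkd} gives $|\sfd_{qp}|\le(2C)^\nu(2\nu)^{\nu/m}$.
\end{proof}

\subsection{The $\tau$-function and the Painlev\'e property}
\label{sec:main}

\begin{theorem}\label{thm:KP}
Let $2\le m<n$ be coprime, and let $\LL$ be any solution of the Zakharov-Shabat system \eqref{ZS} that is holomorphic near the origin. Let $\tau$ be the Widom $\tau$-function of the family $W(y,t)$, with $\Lambda_j=z^j$. Then, for some polydisc $\Omega$ centred at $(y,t)=(0,0)$, the function $\tau$ is holomorphic on $\C^J\times\Omega$, satisfies \eqref{growth}, and
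\[
a_1=\pa_x^2\log\tau .
\]
All the coefficients $a_1,\dots,a_{n-1}$ continue to meromorphic functions on $\C^J\times\Omega$, with poles only where $\tau$ vanishes.
\end{theorem}

\begin{proof}
We first restore the times $x_j$, $j\in J\setminus\{1\}$. Let $\mathfrak i$ be the ideal they generate. Since the $D_j$ commute, the series $\psi$ of Lemma \ref{lem:wave} extends uniquely to a formal power series in these times satisfying $D_j\psi=0$ for $j\in J$. The equations $D_m\psi=D_n\psi=0$ persist, by uniqueness.

Each Taylor coefficient of the extension is an ordinary differential operator in $x$ applied to the original $\psi$. This has two consequences. First, all Taylor coefficients of $e^{-z^my-z^nt}\psi$ at $\xb=0$ lie in $W(y,t)$. Second,
\[
\psi=K\,g\,e^{z^my+z^nt},\qquad g=\exp\sum_{j\in J}x_jz^j,
\]
where $K$ is a power series in the restored times whose coefficients are pseudodifferential operators. It satisfies
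\begin{equation}\label{sato}
\pa_{x_j}K=B_jK-K\pa^j,\qquad j\in(J\setminus\{1\})\cup\{m,n\}.
\end{equation}

We claim that $K=1+O(\pa^{-1})$. This holds modulo $\mathfrak i$. Suppose that it holds modulo $\mathfrak i^d$, and compute modulo $\mathfrak i^d$. Equation \eqref{sato} for $j=m$ gives $B_m=(K\pa^mK^{-1})_+$. The second formula of \eqref{roots}, applied both to $\LL$ and to $K\pa K^{-1}$, then gives $B_j=(K\pa^jK^{-1})_+$ for $j<m$. By \eqref{sato}, all the derivatives $\pa_{x_j}K$, $j\in J\setminus\{1\}$, have negative order. So the claim holds modulo $\mathfrak i^{d+1}$, and it follows by induction.

Write $K=1+\sum w_s\pa^{-s}$. By Proposition \ref{prop:W}, Proposition \ref{prop:widom} applies to $G=1+\sum w_sz^{-s}$, with $\gamma=m$ and $E=1$. It shows that $\tau$ is holomorphic on $\C^J\times\Omega$ and satisfies \eqref{growth}, and that
\[
w_s=\tau_s/\tau,\qquad w_1=-\pa_x\log\tau .
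\]
Finally, \eqref{sato} for $j=n$ gives $(\LL^n)_+=(K\pa^nK^{-1})_+$. So $a_1,\dots,a_{n-1}$ are the first $n-1$ coefficients of $K\pa K^{-1}$. They are therefore differential polynomials in the $w_s$, and $a_1=-\pa_xw_1$. These identities hold for the Taylor series in $\xb$ at every $(y,t)\in\Omega$, and hence for the functions.
\end{proof}

\begin{corollary}\label{cor:KP}
Let $u$ be a holomorphic solution of the KP equation \eqref{KP} on $\Delta\times\Omega'$, where $\Delta\subset\C$ is a disc and $\Omega'\subset\C^2$ is any domain.
\begin{enumerate}
\item[(a)] The solution continues to a meromorphic function on $\C\times\Omega'$. Locally on $\Omega'$ it equals $2\pa_x^2\log\tau$, where $\tau$ is a Fredholm determinant that is entire in $x$, with $\log|\tau|\le C(1+|x|^4)$.
\item[(b)] If $u(\cdot,y,t)$ continues to an entire function for some $(y,t)\in\Omega'$, that function is a polynomial of degree at most $2$.
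\end{enumerate}
Moreover, let $S\subset\C^3$ be an analytic hypersurface and $P\in S$. Suppose that $P$ is an isolated point of the intersection of $S$ with the line through $P$ in the $x$-direction. If a solution is holomorphic, possibly multivalued, on the complement of $S$ near $P$, then each of its branches is single-valued and meromorphic near $P$.
\end{corollary}

\begin{proof}
For (a), apply Theorem \ref{thm:KP} with $(m,n)=(2,3)$ at each point of $\{x_0\}\times\Omega'$, where $x_0\in\Delta$. The continuations agree on overlaps. In (b), a zero of $\tau(\cdot,y,t)$ would be a pole of $u(\cdot,y,t)$. So there is none, and by Hadamard's theorem $\log\tau(\cdot,y,t)$ is a polynomial of degree at most $4$.

For the last statement, choose a small polydisc $\Delta\times\Omega'$ around $P$ and a disc $\Delta'\subset\Delta$ such that $\Delta'\times\Omega'$ does not meet $S$. By (a), any branch on $\Delta'\times\Omega'$ continues meromorphically to $\C\times\Omega'$. Its continuation along any path in the connected set $(\Delta\times\Omega')\setminus S$ agrees with this meromorphic function.
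\end{proof}

The principal part of \eqref{KP} is $\pa_x^4$. So the last statement applies at every noncharacteristic point of $S$, which is the Painlev\'e property in the sense of \cite{WTC,Ward}.

\begin{remark}
Consider a formal solution of the whole KP hierarchy whose coefficients converge near the origin on each coordinate subspace $\C^k$. Theorem \ref{thm:KP}, with $n=m+1$ and $m$ large, shows that they are then meromorphic on the whole of every $\C^k$.
\end{remark}

\section{Determinant and Pfaffian $\tau$-functions for the Drinfeld-Sokolov hierarchies}
\label{sec:DS}

We recall some standard facts from \cite{Kos,DS}. Let $\grg=\bigoplus_k\grg_k$ be a simple Lie algebra with its principal grading and Coxeter number $h$. Put $\mathfrak b:=\bigoplus_{k\le0}\grg_k$ and $\mathfrak n:=\bigoplus_{k<0}\grg_k$. Extend the grading to $\grg((z^{-1}))$ by $\deg z=h$, and set
\[
\Lambda:=\sum_iE_i+zE,
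\]
where the $E_i$ are the simple root vectors and $E$ is a lowest root vector. The element $\Lambda(1)$ is regular semisimple. The centralizer $\grs$ of $\Lambda$ is abelian and graded, and $\grg((z^{-1}))=\grs\oplus\operatorname{im}\ad\Lambda$.

If $m$ is prime to $h$, the degree $m$ part of $\grs$ is spanned by an element $\Lambda_m$. Its value $\Lambda_m(1)$ is an eigenvector of a Coxeter transformation for a primitive $h$th root of unity, and is therefore regular. So $\ad\Lambda_m(1)$ is invertible on $\grm:=[\Lambda(1),\grg]$.

The Lax operator is $\LL_1=\pa_x+\Lambda+Q$, with $Q$ taking values in $\mathfrak b$. The dependent variables of the hierarchy are the differential polynomials in $Q$ that are invariant under gauge transformations with values in $\exp\mathfrak n$. There is a unique series $U$ of negative degree in $\operatorname{im}\ad\Lambda$, whose coefficients are differential polynomials in $Q$, such that
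\begin{equation}\label{DSlemma}
e^{-\ad U}\LL_1=\pa_x+\Lambda+H_1,
\end{equation}
with $H_1\in\grs$ of negative degree.

Fix $m\ge2$ prime to $h$, and homogeneous elements $\Lambda_j\in\grs$ of degrees $j\in J$, $0<j<m$, with $\Lambda_1=\Lambda$. In a canonical gauge, a solution of the flows generated by the $\Lambda_j$ and by $\Lambda_m$ is a family of commuting operators
\begin{equation}\label{DSsystem}
\LL_j=\pa_{x_j}+\Lambda_j+Q_j\quad(j\in J),\qquad \mathcal M=\pa_t+\Lambda_m+Q_m .
\end{equation}
Here $Q_1=Q$, and all the $Q_j$ take values in $\grg[z]$. For $j\in J$, the difference $\Lambda_j+Q_j-e^{\ad U}\Lambda_j$ has negative degree. Of $Q_m$ we require only that its degree be less than $m$, which allows lower flows to be added with time dependent coefficients.

We regard $\grg$ as acting in a nontrivial irreducible representation $V$.

\begin{theorem}\label{thm:DS}
Let \eqref{DSsystem} be any solution that is holomorphic near the origin. There are a disc $\Omega$ centred at $t=0$ and a family $W(t)$ of Gevrey order $h/m$ on $\Omega$ with the following properties.
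\begin{enumerate}
\item[(a)] Its Widom $\tau$-function is holomorphic on $\C^J\times\Omega$ and satisfies \eqref{growth}.
\item[(b)] The potential $Q$ is gauge equivalent to $[E,\tau_1]/\tau$, with $\tau_1$ as in Proposition \ref{prop:widom}. So all the dependent variables are meromorphic on $\C^J\times\Omega$.
\item[(c)] If $V$ is an orthogonal representation, then $\tau=\tau_O^2$, where $\tau_O$ is the convergent Pfaffian series \eqref{pf} in an orthonormal basis of $V$.
\end{enumerate}
\end{theorem}

\begin{proof}
The operators $e^{-\ad U}\LL_j$ and $e^{-\ad U}\mathcal M$ commute with \eqref{DSlemma}. Their components in $\operatorname{im}\ad\Lambda$ must vanish, since the term of highest degree in such a component would commute with $\Lambda$. Hence
\begin{equation}\label{abelian}
e^{-\ad U}\LL_j=\pa_{x_j}+\Lambda_j+H_j,\qquad e^{-\ad U}\mathcal M=\pa_t+\Lambda_m+H_m,
\end{equation}
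with $H_j,H_m\in\grs$. For $j\in J$ the degree of $H_j$ is negative.

We estimate $U$ at $\xb=0$. Replace each homogeneous element $X(z)$ of degree $k$ by $\eps^{-k}X(1)$. In $V$, this amounts to putting $z=\eps^{-h}$ and conjugating by a diagonal matrix of powers of $\eps$. Then $U\in\eps\,\grm[[t,\eps]]$, and $\hat Q:=\eps^mQ_m$ is a polynomial in $\eps$, divisible by $\eps$, with holomorphic coefficients. Let $\operatorname{pr}$ be the projection onto $\grm$ along the centralizer of $\Lambda(1)$. The second equation of \eqref{abelian} gives
\[
\operatorname{pr}\Big(e^{-\ad U}\big(\Lambda_m(1)+\hat Q\big)+\frac{1-e^{-\ad U}}{\ad U}\,\eps^m\pa_tU\Big)=0 .
\]
Isolating the term $[\Lambda_m(1),U]$, we obtain
\begin{equation}\label{fixedU}
U=-\big(\ad\Lambda_m(1)\big)^{-1}\operatorname{pr}\big(\hat Q+\eps^m\pa_tU+\mathcal N\big),
\end{equation}
where $\mathcal N$ is an entire function of $(U,\hat Q,\eps^m\pa_tU)$ vanishing to second order at zero.

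Fix $r$ small. By Lemma \ref{lem:norm}, $|\!|\!|\hat Q|\!|\!|=O(\delta)$, and $\eps^m\pa_t$ has norm $O(\delta^2)$. So for a large constant $C$ and small $\delta$, the right side of \eqref{fixedU} is a contraction of the ball of radius $C\delta$ in $\eps\,\grm[[t,\eps]]$. It is also a contraction for the $\eps$-adic topology, so its formal fixed point is unique. Hence $U$ and $e^{\pm U}$ have finite norm. Each matrix entry of the coefficient of $z^{-k}$ in $e^{\pm U}$ appears at order $\eps^{hk+O(1)}$. By Lemma \ref{lem:norm}(c), this coefficient is bounded, on $\Omega=\{|t|<r/4\}$, by
\begin{equation}\label{Ubound}
C^{k+1}(k+1)^{hk/m}.
\end{equation}

The form $\sum_{j\in J}H_j\,dx_j$ is closed in $\xb$, because the $\LL_j$ commute. Set
\[
\Theta:=e^U\exp\Big(-\int_0^{\xb}\sum_{j\in J}H_j\,dx_j\Big)=\Theta_0+O(z^{-1}),\qquad G:=\Theta^{-1}\Theta_0 .
\]
Then $\Theta^{-1}\LL_j\Theta=\pa_{x_j}+\Lambda_j$, the matrix $\Theta_0$ lies in $\exp\mathfrak n$, and $G=\II+O(z^{-1})$. Write $\Theta_0^{-1}\LL_j\Theta_0=\pa_{x_j}+\Lambda_j+\tilde Q_j$, where $\tilde Q_j$ is polynomial in $z$. Then
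\begin{equation}\label{Geq}
\pa_{x_j}(gG)=gG\,(\Lambda_j+\tilde Q_j).
\end{equation}
So the columns of all Taylor coefficients of $gG$ lie in
\[
W(t):=G(0,t)\,\HH_+ .
\]

This subspace has the form \eqref{graph}, with $\sfd=G\,\Pi_-G^{-1}$ evaluated at $\xb=0$, where $\Theta=e^U$. The block $\sfd_{qp}$ is a sum of at most $p+q$ products of coefficients of $G$ and $G^{-1}$, whose orders in $z^{-1}$ add up to $p+q$. By \eqref{Ubound}, it satisfies \eqref{gevrey} with $\gamma=m/h$. The diagonal conjugation used above also gives
\[
\|g^{\pm1}\|\le C|z|^C\exp\Big(C\sum_{j\in J}|x_j||z|^{j/h}\Big),\qquad |z|\ge1,
\]
and \eqref{gbound} follows by Young's inequality and the maximum principle.

Proposition \ref{prop:widom} now gives (a). For $j=1$, multiply \eqref{Geq} by $g^{-1}$ and take the constant term in $z$. This gives $\tilde Q_1=[E,G_1]$, which with \eqref{Gs} proves (b). If $V$ is orthogonal, $G(0,t)$ preserves the residue form. Then $W(t)$ is isotropic, and (c) follows from Proposition \ref{prop:widom}(c).
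\end{proof}

\section{Examples and applications}
\label{sec:examples}

\subsection{Sharpness}

The order $4$ in Corollary \ref{cor:KP} is attained. Near $y=1$, equation \eqref{KP} has the solution
\[
u=-\frac{x^2}{2y^2}=2\pa_x^2\log\exp\Big(-\frac{x^4}{48y^2}\Big).
\]

There is no continuation theorem in $y$ or $t$. By the Cauchy-Kovalevskaya theorem, the values of $u,u_x,u_{xx},u_{xxx}$ at $x=0$ may be arbitrary holomorphic germs in $(y,t)$, including ones with natural boundaries. In contrast, the values at $t=0$ are very restricted. For instance, by Corollary \ref{cor:KP}(b), no solution with $u(x,y,0)=e^{-x^2-y^2}$ is holomorphic near any point of the plane $t=0$.

Coprimality is necessary in Theorem \ref{thm:KP}. If $d:=\gcd(m,n)>1$, take $J=\{1\}$ and
\[
B_m=\big(\pa^d+a(x)\big)^{m/d},\qquad B_n=\big(\pa^d+a(x)\big)^{n/d}.
\]
This solves \eqref{ZS} for every holomorphic germ $a(x)$.

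\subsection{The BKP equation}

The BKP equation \cite{DJKM} is a reduction of the system \eqref{ZS} with $J=\{1\}$ and $(m,n)=(3,5)$, in which
\begin{equation}\label{B3}
B_3=\pa^3+u\pa .
\end{equation}
Its solutions are meromorphic in $x$ by Theorem \ref{thm:KP}. As in the orthogonal case of Theorem \ref{thm:DS}, the determinant turns out to be a square.

\begin{proposition}
Every local holomorphic solution of the BKP equation has the form $u=6\pa_x^2\log\tau_B$, where $\tau_B$ is holomorphic on $\C\times\Omega$, of order at most $3$ in $x$, and $\tau_B^2=\tau$.
\end{proposition}

\begin{proof}
We have $u=3\pa_x^2\log\tau$. Since $\C\times\Omega$ is simply connected, it suffices to show that every component of the divisor of $\tau$ has even multiplicity. No component is a union of lines in the $x$-direction, because $\tau=1$ at $x=0$. So near a generic point of a component of multiplicity $k$, we can write $\tau$ as a unit times $\xi^k$, where $\xi=x-x_0(y,t)$. Then $u+3k\xi^{-2}$ is holomorphic.

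With primes denoting $x$-derivatives, the equation $D_3\psi=0$ reads
\[
3w_{s+1}'+3w_s''+w_{s-1}'''+uw_s+uw_{s-1}'=\pa_yw_{s-1}.
\]
By induction, $w_s=c_s\xi^{-s}+O(\xi^{1-s})$, with $c_0=1$. The right side does not affect the most singular terms. Since $\tau w_s$ is holomorphic, $c_s=0$ for $s>k$. It follows that $\chi(\xi):=e^\xi\sum_{s\le k}c_s\xi^{-s}$ is a meromorphic solution of
\[
\chi'''-3k\xi^{-2}\chi'=\chi .
\]
The three functions $\chi(\omega\xi)$, $\omega^3=1$, are linearly independent solutions. Their span contains elements with three distinct orders at $\xi=0$. These orders are integer roots $l$ of the indicial polynomial $l\big((l-1)(l-2)-3k\big)$. One of them is nonzero, so $3k=(l-1)(l-2)$ is even.
\end{proof}

\subsection{String equations}

Let $L=\pa^k+\sum_{i\ge2}u_i(x)\pa^{k-i}$ and $M=\pa^l+\sum_{i\ge1}v_i(x)\pa^{l-i}$ be operators of coprime orders $k,l\ge2$, with holomorphic coefficients near some point. The string equation is
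\begin{equation}\label{string}
[L,M]=1 .
\end{equation}
Its isomonodromic interpretation is due to Moore \cite{Moore}.

\begin{proposition}
For every solution of \eqref{string}, the coefficients $u_i$ are meromorphic on $\C$, of Nevanlinna order at most $2(k+l)/(k+l-1)$.
\end{proposition}

\begin{proof}
Put $m=k+l$. For $s$ near $1$, let $L_s$ and $M_s$ have coefficients $s^iu_i(sx)$ and $s^iv_i(sx)$. Then $[L_s,M_s]=s^m$ and $s\pa_sL_s=kL_s+[x\pa,L_s]$. Defining $t$ by $dt=-ks^{-m-1}ds$, we obtain
\[
\pa_tL_s=[P,L_s],\qquad P:=L_sM_s-\frac{s^m}{k}\,x\pa ,
\]
where $P$ is monic of order $m$.

Write the compatible equations $L_s\psi=z\psi$, $\pa_t\psi=P\psi$ as a system for $(\psi,\pa\psi,\dots,\pa^{k-1}\psi)$. Its matrices are $\Lambda+Q$ and $\Lambda^m+Q_m$, with $Q$ in companion form and $Q_m$ polynomial in $z$, of principal degree less than $m$. The trace of $Q_m$ is independent of $x$, so its scalar part may be dropped. After changing the signs of $x$ and $t$, this is a system \eqref{DSsystem} for $\mathfrak{sl}_k$, with $J=\{1\}$ and $m$ prime to $h=k$.

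The $u_i$ are its dependent variables at $s=1$. By Theorem \ref{thm:DS}, they are differential polynomials in quotients of entire functions of order at most $2m/(m-1)$.
\end{proof}

For $(k,l)=(2,3)$, equation \eqref{string} is the first Painlev\'e equation. We recover the optimal bound $5/2$ for the order of its solutions, due to Steinmetz \cite{Ste} and Shimomura \cite{Shi}.

\section{Summary and future directions}

Widom determinants, once their initial data are allowed to diverge at a Gevrey rate, represent every local holomorphic solution of the KP equation. The same holds for all Zakharov-Shabat systems whose two highest orders are coprime, and for Drinfeld-Sokolov flows of degree $m\ge2$ prime to the Coxeter number. In each case the Painlev\'e property follows, together with the growth bound \eqref{growth}.

Two questions remain. For KP we have shown that a holomorphic solution gives a subspace of Gevrey order $1/m$, but we have not characterized the subspaces that arise, since holomorphic dependence on the highest time imposes a further condition. For BKP we have shown that $\tau$ has a holomorphic square root, but have not written it as a Pfaffian. This would require a wave function that satisfies both the orthogonality constraint and the estimate of Proposition \ref{prop:gevrey}, and it would lead to a convergent expansion in $Q$-Schur functions of the kind observed in the examples of \cite{BDH}.

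\end{document}
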